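# Fully Dynamic $k$-Vertex Connectivity in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we give a deterministic data structure that maintains a graph under edge insertions and deletions and decides whether two given vertices are $k$-vertex-connected, in polylogarithmic amortized time per operation. It also maintains whether the whole graph is $k$-connected. Such bounds were known only for $k\le 2$; already for $k=3$ the best update time was $O(n)$. The same structure handles $k$-edge connectivity, where the best bound for $k\geq 3$ was $n^{o(1)}$. The proof is a dynamic version of the thresholded well-linked decomposition of Chalermsook et al.

## 1. Introduction

Let $G$ be a simple undirected graph on $n$ vertices that undergoes edge insertions and deletions. Write $\kappa(x,y)$ for the maximum number of internally vertex-disjoint $x$–$y$ paths, and $\lambda(x,y)$ for the maximum number of edge-disjoint ones. Their minima over all pairs are the vertex connectivity $\kappa(G)$ and the edge connectivity $\lambda(G)$. We show that these quantities can be maintained up to any constant threshold $k$ in polylogarithmic time.

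### Previous results

**Thresholds $k\le2$.** Polylogarithmic amortized bounds go back to Henzinger and King [12] and, deterministically, to Holm, de Lichtenberg and Thorup [13]. The best bound for 2-vertex connectivity is $O(\log^2 n\,(\log\log n)^2)$, by Holm, Nadara, Rotenberg and Sokołowski [14]. Meierhans, Probst Gutenberg and Yeh [19] recently obtained randomized polylogarithmic worst-case bounds for connectivity and 2-edge connectivity.

**Vertex connectivity, $k\ge3$.** Eppstein, Galil, Italiano and Nissenzweig [10] obtained update time $O(n)$ for $k=3$ and $O(n\alpha(n))$ for $k=4$. Sankowski [23] obtained $O(n^{1.575}+k^2n)$ for general $k$. For fixed $k$, Korhonen [18] tests $k$-connectivity from scratch in linear time. With insertions only, Adena, Henzinger, Kern and Rutschmann [1] maintain $\kappa=\kappa(G)$ in $O(\kappa^4\log^2n)$ amortized time using randomization; their paper also surveys the area. To our knowledge, no fully dynamic algorithm for general graphs with $o(n)$ time per operation was known for any $k\ge3$.

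**Edge connectivity, $k\ge3$.** Chalermsook et al. [5] obtained polylogarithmic time *offline*, when all operations are known in advance. Online, Jin and Sun [16] obtained $n^{o(1)}$ worst-case time for pairwise queries with $k=(\log n)^{o(1)}$. For $\lambda(G)$, time $n^{o(1)}$ is due to Jin, Sun and Thorup [17] and, for larger thresholds, to El-Hayek, Henzinger and Li [9]. No online polylogarithmic bound was known, even with amortization and randomization.

### New results

**Theorem 1.** Let $1\le k<n$. There is a deterministic data structure that maintains an initially edgeless $n$-vertex graph $G$ under edge insertions and deletions, and does the following in amortized time $(2^k\log n)^{O(k)}$ per update or query.

- **(a)** Given $x\ne y$, it returns $\min\{k,\kappa(x,y)\}$ and $\min\{k,\lambda(x,y)\}$, with a minimum separator for each value below $k$.
- **(b)** Given also a set $D$ of at most $k$ vertices other than $x,y$, it returns $\min\{k,\kappa_{G-D}(x,y)\}$.
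- **(c)** After $n\,(2^k\log n)^{O(k)}$ preprocessing time, it maintains $\min\{k,\kappa(G)\}$ and $\min\{k,\lambda(G)\}$, with a minimum cut for each value below $k$.

The time per operation is polylogarithmic for every fixed $k$, and is $n^{o(1)}$ for $k=o(\sqrt{\log n})$. Our bounds are amortized, so they do not subsume the worst-case bounds above.

We derive Theorem 1 from a theorem on hypergraphs. A *hypergraph* is a finite set $H$ of *pins* $(x,e)$, where $x$ is a *node* and $e$ is a *net* (a hyperedge). Let $\lambda_H(x,y)$ be the least number of nets whose removal disconnects node $x$ from node $y$. A node without pins is regarded as isolated.

**Theorem 2.** Let $H$ be an initially empty hypergraph that never has more than $N$ pins, with nodes and nets named by integers at most $N^{O(1)}$. A deterministic data structure supports pin insertions, pin deletions, and queries for $\min\{k,\lambda_H(x,y)\}$ in amortized time $(2^k\log N)^{O(k)}$. If the answer is below $k$, it also returns a minimum separating set of nets.

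### Ideas and their sources

The starting point is the key idea of Chalermsook et al. [5], which builds on Chuzhoy [7]. A cluster whose boundary is well-linked *up to threshold $k$* can be contracted without changing small cuts. Any other cluster has a *violating cut*, and a potential function controls the cost of splitting along such cuts. We use the hypergraph form of this notion, as in Robertson and Seymour [22] and Korhonen [18].

Jin and Sun [16] stack sparsifiers from [5] in a hierarchy. There the number of changes is multiplied at each level, which leads to $n^{o(1)}$ time; see the discussion in [19]. Two new ingredients remove this loss.

1. **Repairs do not compound.** When a cluster is split, both halves stay in the same cluster of the next level, and that cluster gains no terminals. Each level therefore has its own potential, which repairs at other levels do not raise.
2. **Ordinary dynamic connectivity finds the necessary cuts.** We maintain the components of a cluster after removing each member of a fixed small family of net sets. If a violating cut exists, these components reveal either a violating cut or a sparse cut. We can afford to split along either. No expander decomposition is computed.

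The second ingredient is related to colour coding and randomized contractions [3, 6]. Splitting along sparse cuts as they appear is also the approach of [15]. Other standard tools are credited where they are used.

## 2. Preliminaries

Let $V(H)$ and $E(H)$ be the nodes and nets that occur in pins of $H$, and let $|H|$ be the number of pins. For $A\subseteq V(H)$:

- $H[A]$ is the set of pins whose node lies in $A$, and $\operatorname{vol}(A)=|H[A]|$;
- $E(A)$ is the set of nets that *meet* $A$, that is, have a pin in $H[A]$;
- $\delta_H(A)=E(A)\cap E(V(H)\setminus A)$.

Thus $\lambda_H(x,y)$ is the minimum of $|\delta_H(A)|$ over sets $A$ containing $x$ but not $y$.

Logarithms are binary. We work on a word RAM with $\Theta(\log N)$-bit words. We may assume $k^2\le\log N$, since otherwise recomputation from scratch meets the claimed bound. We increase $N$ by $4k$ to leave room for temporary pins. The notation $O^*(\cdot)$ hides factors $(2^k\log N)^{O(k)}$. Dictionaries and priority queues are balanced search trees. Fix
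$$
\Gamma=4^k,\quad \Lambda=\lceil\log N\rceil+2,\quad \Delta=8\Gamma,\quad 
\varepsilon=\frac1{16\Gamma\Lambda},\quad \theta=\frac{2k}{\varepsilon},\quad q=2^k\theta .
$$

**Dynamic connectivity.** The deterministic algorithm of [13] maintains a spanning forest of an initially edgeless graph on $O(N)$ vertices in $O(\log^2N)$ amortized time per edge update. Each update changes at most two forest edges. Vertices can be allocated on demand.

We store an Euler tour of each tree in a balanced binary tree [12]. We can then identify the component of a vertex and list a component in linear time. We can also keep, for each component, a value obtained by merging vertex labels along the binary tree. This takes $O(\log N)$ merges per update.

**Lemma 3 (isolating families).** For positive integers $r,p$ and $M\ge4$, there is an explicit family $\mathcal F(r,p)$ of $(rp\log M)^{O(r)}$ subsets of $\{1,\dots,M\}$, including $\emptyset$, with the following property. For every set $F$ of size at most $r$ and every multiset $Z$ disjoint from $F$, some member contains $F$ and at most $|Z|/p$ elements of $Z$, counted with multiplicity. In particular, if $|Z|<p$, this member avoids $Z$. Membership can be tested in $O(r)$ time.

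*Proof.* For each of the first $rp\lceil\log M\rceil$ primes $\pi$, include every union of at most $r$ residue classes modulo $\pi$. The size bound follows because the $j$-th prime is $O(j^2)$.

Let $R_\pi$ be the union of the classes that meet $F$. An element $z\notin F$ lies in $R_\pi$ only if $\pi$ divides $z-f$ for some $f\in F$. This holds for at most $r\log M$ primes, which is at most a $1/p$ fraction of those used. Now average over $\pi$. ∎

**Summaries.** We use the summaries of Misra and Gries [20], whose mergeability was observed in [2]. A *summary* of a multiset $P$ is obtained by repeatedly deleting one copy each of $k$ distinct values, until fewer than $k$ distinct values remain. Its *loss* $d$ is the total number of copies deleted. Every summary satisfies:

- **(S1)** $P$ has fewer than $k+d$ distinct values.
- **(S2)** If $|F|<k$ and $P$ has $b$ elements outside $F$, counted with multiplicity, then $d\le kb$.
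- **(S3)** $d=0$ if and only if $P$ has fewer than $k$ distinct values. In that case the summary is $P$.

Properties (S1) and (S3) are immediate. Property (S2) holds because each deletion step removes an element outside $F$. To merge two summaries, add them and continue deleting. With counters this takes $O(k^2)$ time, and the result is a summary of the sum of the two multisets.

## 3. Linked clusters

This section gives hypergraph versions of the contraction and splitting arguments of [5].

Let $J$ be a hypergraph with a set $T\subseteq E(J)$ of *terminal* nets. Write $T(A)=T\cap E(A)$ and $\bar A=V(J)\setminus A$. A set $A$ is **violating** if
$$|\delta_J(A)|<\min\{k,\ |T(A)|,\ |T(\bar A)|\}.$$
The pair $(J,T)$ is **linked** if no set is violating. A violating set is nonempty, and its complement is also violating. Since $|T|=|T(A)|+|T(\bar A)|-|\delta_J(A)\cap T|$, every $A$ satisfies
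$$|T(\bar A)|-|\delta_J(A)|=|T|-|T(A)|-|\delta_J(A)\setminus T|.\tag{1}$$

A *clustering* of $H$ is a pair $(\mathcal P,T)$. Here $\mathcal P$ partitions $V(H)$ into *clusters*, and $T\subseteq E(H)$ contains every net that meets two or more clusters. The set $T$ may contain other nets too. A cluster $X$ is linked if $(H[X],T(X))$ is linked. The *quotient* is the hypergraph
$$H'=\{(X,e):X\in\mathcal P,\ e\in T(X)\}.$$
Note that $E(H')=T$ and $|H'|\le |H|$. A cluster without terminals does not occur in $H'$.

**Lemma 4 (contraction).** Suppose all clusters are linked, and $\{s\}$ and $\{t\}$ are distinct clusters. Then every set of nets that separates $\{s\}$ from $\{t\}$ in $H'$ separates $s$ from $t$ in $H$, and
$$\min\{k,\lambda_H(s,t)\}=\min\{k,\lambda_{H'}(\{s\},\{t\})\}.$$

*Proof.* A path in $H$ changes cluster only through terminal nets. It therefore projects to a walk in $H'$ that uses a subset of its nets. This proves the first claim and the inequality $\le$.

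Conversely, let $s\in A$, $t\notin A$ and $|\delta_H(A)|<k$. Suppose a cluster $X$ has nodes on both sides, and put $D=\delta_{H[X]}(A\cap X)$. Then $D\subseteq\delta_H(A)$, so $|D|<k$. As $X$ is linked, $|T(A\cap X)|\le|D|$ or $|T(X\setminus A)|\le |D|$.

In the first case, we claim that
$$\delta_H(A\setminus X)\subseteq(\delta_H(A)\setminus D)\cup T(A\cap X).$$
Let $e\in\delta_H(A\setminus X)$. If $e$ meets $A\cap X$, then it meets both $X$ and another cluster, so $e\in T(A\cap X)$. Otherwise $e\notin D$ and $e$ meets the complement of $A$, so $e\in\delta_H(A)\setminus D$. This proves the claim, and hence $|\delta_H(A\setminus X)|\le|\delta_H(A)|$.

In the second case, the same argument applied to the complement gives $|\delta_H(A\cup X)|\le|\delta_H(A)|$.

Repeating this step turns $A$ into a union of clusters that still separates $s$ from $t$, without enlarging the cut. The resulting cut is also a cut of $H'$. ∎

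Define
$$g(h)=\sum_{j=0}^{h-1}2^{\min\{j,2k\}}.$$
Then $g(0)=0$, and the increments of $g$ are nondecreasing and lie in $[1,\Gamma]$. In particular, $g(h)\ge h$ and $g(a)+g(b)\le g(a+b)$.

**Lemma 5 (splitting).** Given $(J,T)$ and $A\subseteq V(J)$, let $D=\delta_J(A)$, $h=|T|$, $a=|T(A)\cup D|$ and $b=|T(\bar A)\cup D|$. Then
$$g(a)+g(b)\le g(h)+2\Gamma|D|.$$
If $A$ is violating, then $g(a)+g(b)\le g(h)$.

*Proof.* We have $a+b=h+2|D|-|D\cap T|\le h+2|D|$, which gives the first claim.

By (1), $h-a=|T(\bar A)|-|D|$, and symmetrically $h-b=|T(A)|-|D|$. So if $A$ is violating, then $a,b<h$ and $a+b\le h+2k-2$. Assume $a\le b$. If $a\le2k$, then
$$g(a)=2^a-1<g(b+1)-g(b)\le g(h)-g(b).$$
If $a>2k$, then
$$g(a)<(a-2k+1)\Gamma\le(h-b)\Gamma=g(h)-g(b).\qquad∎$$

## 4. Testing one cluster

Call a nonterminal net of $(J,T)$ **heavy** if it has more than $\Delta$ pins. Call a node set $A$ **sparse** if $|\delta_J(A)|\le\varepsilon\operatorname{vol}(A)$.

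**Proposition 6 (tester).** There is a deterministic structure that maintains an initially empty pair $(J,T)$ with $|J|\le N$ under three updates: insert a pin, delete a pin, and make a net terminal. When the first pin of a net is inserted, the caller says whether the net is terminal. Updates take $O^*(1)$ amortized time. An operation **Find** returns one of the following:

1. a heavy net, in $O^*(1)$ time;
2. a nonempty sparse or violating set $A$ with $\operatorname{vol}(A)\le|J|/2$, in $O^*(\operatorname{vol}(A))$ time;
3. the correct statement that $(J,T)$ is linked, in $O^*(1)$ time.

The rest of this section proves the proposition. We write $\delta=\delta_J$.

### 4.1 The structure

To make a net terminal, we delete all its pins and reinsert them as pins of a terminal net. Each inserted pin is treated this way at most once. We may therefore assume that the status of a net never changes while it exists. We keep the pins of each net, their number, and a list of the heavy nets.

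Encode nets and pins as integers at most $N^{O(1)}$, and let $\mathcal F=\mathcal F(2k,p)$ with $p=q+k\Delta+1$. Then $|\mathcal F|=O^*(1)$. For each pair $R,Q\in\mathcal F$, read $R$ as a set of nets and $Q$ as a set of pins. We maintain the components of a graph $G_{R,Q}$ that has one vertex for each node, net and pin of $J$. Its edges are as follows:

- the pin $(x,e)$ is always adjacent to the node $x$;
- it is adjacent to the net $e$ if $e\notin R$, or if both $e\notin T$ and $(x,e)\in Q$.

A *block* is the set of nodes in a component of $G_{R,Q}$, provided this set is nonempty. For a block $S$, let $K(S)=R\cap E(S)$. A net outside $R$ meets only one block, so
$$\delta(S)\subseteq K(S).\tag{2}$$

By merging vertex labels, we maintain three values for each block $S$:

- $\operatorname{vol}(S)$, which is the number of pin vertices in its component;
- $|T(S)\setminus R|$, which is the number of net vertices from $T\setminus R$ in its component;
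- a summary, with loss $d(S)$, of the multiset that has one copy of $e$ for each pin $(x,e)$ with $x\in S$ and $e\in R$.

The distinct values of this multiset form $K(S)$. If $d(S)=0$, then $|K(S)|<k$ and we know $K(S)$, and hence also $|T(S)|$.

Find returns a heavy net if there is one. Otherwise it tries the following tests for every pair $(R,Q)$, and reports "linked" if all of them fail.

**Test 1.** Is there a block $S$ with $k+d(S)\le\varepsilon\operatorname{vol}(S)$ and $\operatorname{vol}(S)\le|J|/2$?

If so, return $S$. It is sparse by (2) and (S1).

**Test 2.** Is $|J|\ge4\theta$, and is there a set $K$ such that the blocks with $d(S)=0$, $K(S)=K$ and $\operatorname{vol}(S)<\theta$ have total volume at least $\theta$?

If so, collect such blocks until their union $A$ has volume at least $\theta$, and return $A$. Then $\operatorname{vol}(A)<2\theta\le|J|/2$ and $|\delta(A)|\le|K|<k<\varepsilon\theta$. So $A$ is sparse.

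**Test 3.** Is there a block $S$ with $d(S)=0$ and $\operatorname{vol}(S)\le q$ such that
$$|K(S)|<|T(S)|\qquad\text{and}\qquad |T(S)|+|K(S)\setminus T|<|T|\ ?\tag{3}$$

If so, $S$ is violating. Indeed, (2) gives $|\delta(S)|<\min\{k,|T(S)|\}$, and (1)–(3) give $|\delta(S)|<|T(\bar S)|$. Return whichever of $S,\bar S$ has smaller volume. If this is $\bar S$, then $|J|\le2q$, so it can be listed in $O^*(1)$ time.

**Running time.** For Test 1, keep the blocks that satisfy its first inequality in a priority queue keyed by volume. For Test 2, group the eligible blocks by $K(S)$ in a dictionary, and keep the groups in a priority queue keyed by total volume. For Test 3, keep the blocks that satisfy all conditions except the last in a priority queue keyed by $|T(S)|+|K(S)\setminus T|$.

The entries for a block depend only on its own component. The global quantities $|J|$ and $|T|$ are consulted only during Find. A pin update changes $O(1)$ edges and $O(1)$ components of each $G_{R,Q}$. The stated time bounds follow.

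### 4.2 The answer "linked" is correct

Suppose there is no heavy net but there is a violating set $A$. By taking the complement if necessary, assume $\operatorname{vol}(A)\le|J|/2$. We show that some test succeeds.

**Case 1: $\operatorname{vol}(A)>q$.** Let $F=\delta(A)$, so $|F|<k$. Apply Lemma 3 to the multiset that has one copy of $e$ for each pin $(x,e)$ with $x\in A$ and $e\notin F$. Since $p\ge 2\theta$, we obtain $R\supseteq F$ such that at most $\operatorname{vol}(A)/(2\theta)$ pins of $A$ lie on nets of $R\setminus F$.

Take $Q=\emptyset$. Since $F\subseteq R$, the set $A$ is a union of blocks of $G_{R,Q}$. For a block $S\subseteq A$, let $b(S)$ count its pins on nets of $R\setminus F$. Call $S$ *good* if $b(S)<\operatorname{vol}(S)/\theta$. The other blocks in $A$ have total volume at most $\theta\sum_S b(S)\le\operatorname{vol}(A)/2$. So the good blocks have total volume more than $q/2=2^{k-1}\theta$.

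Suppose some good block $S$ has $\operatorname{vol}(S)\ge\theta$. By (S2),
$$k+d(S)\le k+k\,b(S)\le 2k\operatorname{vol}(S)/\theta=\varepsilon\operatorname{vol}(S).$$
Also $\operatorname{vol}(S)\le\operatorname{vol}(A)\le |J|/2$, so Test 1 succeeds.

Otherwise every good block has $\operatorname{vol}(S)<\theta$ and hence $b(S)=0$. Then $K(S)\subseteq F$ and $d(S)=0$. The set $F$ has at most $2^{k-1}$ subsets, so for some $K$ the good blocks with $K(S)=K$ have total volume at least $\theta$. Also $|J|>2q\ge4\theta$. So Test 2 succeeds.

**Case 2: $\operatorname{vol}(A)\le q$.** Replace $A$ by an inclusion-minimal violating subset, and let $F=\delta(A)$. Removing the nets of $F$ breaks $A$ into connected components, which we call *pieces*.

If $A'$ is a union of pieces, then $\delta(A')=F\cap E(A')$, because every net of $F$ meets $\bar A$. Hence
$$|\delta(A')|\le|F|<\min\{k,|T(\bar A)|\}\le\min\{k,|T(\overline{A'})|\}.$$
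So $A'$ is violating if and only if its *surplus*
$$\sigma(A')=|T(A')|-|\delta(A')|=|T(A')\setminus F|-|(F\setminus T)\cap E(A')|$$
is positive. The minimality of $A$ now has two consequences.

*There are at most $k$ pieces.* Since $\sigma(A)>0$, we can choose $|F\setminus T|+1\le k$ nets in $T(A)\setminus F$. Each lies within one piece. The union of these pieces has positive surplus, so it equals $A$.

*The pieces are connected through $F\setminus T$.* Consider the bipartite incidence graph between the pieces and the nets of $F\setminus T$. Each of its components contains a piece, and $\sigma$ is additive over its components. Some component therefore has positive surplus, and by minimality it is the only component.

This bipartite graph has fewer than $2k$ vertices. Take a spanning tree, and choose one pin that witnesses each tree edge. Let $Q_0$ be the set of these pins, so $|Q_0|<2k$. By Lemma 3 we can choose:

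- $R\supseteq F$ that avoids $E(A)\setminus F$, a set of at most $q<p$ nets;
- $Q\supseteq Q_0$ that avoids all pins $(y,e)$ with $y\notin A$ and $e\in F\setminus T$. There are at most $k\Delta<p$ such pins, because no net is heavy.

We claim that $A$ is a block of $G_{R,Q}$. Each piece is connected there, since $R$ avoids $E(A)\setminus F$. The pins of $Q_0$ join the pieces to each other. A path from $A$ to a node outside $A$ would have to pass from a net of $F$ to a pin whose node is outside $A$. No such edge exists, by the choice of $R$ and $Q$. This proves the claim.

Now $K(A)=F$, so $d(A)=0$ by (S3). Since $A$ is violating, the first inequality in (3) holds, and the second follows from (1). So Test 3 succeeds. This proves Proposition 6. ∎

## 5. The hierarchy: proof of Theorem 2

Let $L=\lceil\log N\rceil$. We maintain hypergraphs $H_0=H,H_1,\dots,H_L$. For each $i<L$ we maintain a clustering $(\mathcal P_i,T_i)$ of $H_i$ whose quotient is $H_{i+1}$. Level $L$ has no clustering.

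Each cluster $X\in\mathcal P_i$ has an identifier, which is its name as a node of $H_{i+1}$. Identifiers persist when the contents of a cluster change, and are recycled from a range of size $O(N)$. The cluster also has a tester for $(H_i[X],T_i(X))$. Every change to this pair is passed to the tester and marks $X$ as *dirty*.

A node that acquires its first pin is placed in a new singleton cluster, except where Split below says otherwise. A node that loses its last pin leaves its cluster, and empty clusters are discarded. A net that loses its last pin in $H_i$ leaves $T_i$.

### 5.1 Primitive steps

Each of the following steps preserves the invariant that $(\mathcal P_i,T_i)$ is a clustering with quotient $H_{i+1}$. The analysis treats each step as atomic.

**Promote$(i,e)$**, for $e\in E(H_i)\setminus T_i$. The net $e$ meets a unique cluster $X$. Add $e$ to $T_i$, and add the pin $(X,e)$ to $H_{i+1}$. There $e$ is a nonterminal net with one pin. So $T_{i+1}$ and $H_{i+2}$ do not change.

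**Split$(i,X,A)$**, for $\emptyset\ne A\subsetneq X\in\mathcal P_i$.

1. Promote every net of $\delta_{H_i[X]}(A)\setminus T_i$.
2. Replace $X$ by the clusters $A$ and $B=X\setminus A$.
3. In $H_{i+1}$, replace the pins of $X$ by those of $A$ and $B$. Whichever of these two nodes have pins are placed in the cluster $Y\in\mathcal P_{i+1}$ that contained $X$.

If $X$ has no terminals after step 1, then step 3 does nothing. In any case $T_i(A)\cup T_i(B)=T_i(X)$, so step 3 does not change the set of nets that meet $Y$. Again $T_{i+1}$ and $H_{i+2}$ do not change.

To implement Split, let $B$ inherit the identifier and tester of $X$, and move the pins of $A$ to a new tester. The cut nets are found by comparing pin counts for the nets of $E(A)$. Only these nets of $E(A)$ need pin changes in $H_{i+1}$. Thus Split uses $O(\operatorname{vol}(A))$ tester and dictionary updates, including those at level $i+1$.

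**Insert$(x,e)$.** If $e$ already occurs in $H_0$, promote it level by level until it occurs in $H_L$. If it is new, declare it terminal at all levels. Put $x_0=x$. For $i=0,\dots,L$, add the pin $(x_i,e)$ to $H_i$ if it is absent, and for $i<L$ let $x_{i+1}$ be the cluster that contains $x_i$.

**Delete$(x,e)$.** Let $x_0=x,x_1,\dots$ be the successive clusters above $x$. Remove $(x_0,e)$ from $H_0$. For $i=0,1,\dots$, as long as $(x_{i+1},e)$ is a pin of $H_{i+1}$ and $e$ no longer meets the cluster $x_{i+1}$, remove that pin.

Insert and Delete each use $O(L)$ tester and dictionary updates.

**Reset$(i)$.** Discard the clusterings at levels $i$ and above. Set $T_i=\emptyset$, and make $V(H_i)$, if nonempty, a single dirty cluster. All $H_j$ with $j>i$ become empty. This costs $O^*(|H_i|+1)$, where discarding a structure is charged to its construction.

### 5.2 The algorithm

**Clean$(i)$.** While $\mathcal P_i$ has a dirty cluster $X$, call Find on its tester.

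- If it returns a heavy net $e$, call Promote$(i,e)$.
- If it returns a set $A$, call Split$(i,X,A)$.
- If it reports "linked", mark $X$ as not dirty.

Termination follows from Lemma 7 below. Clean$(i)$ does not affect lower levels. Hence, after Clean$(0),\dots,$ Clean$(L-1)$, every cluster is linked.

**Updates** call Insert or Delete.

**A query** for $x\neq y$ proceeds as follows.

1. Take new nodes $s,t$. With $4k$ calls to Insert, add $k$ new nets joining $s$ to $x$ and $k$ new nets joining $t$ to $y$.
2. Call Clean$(0),\dots,$ Clean$(L-1)$.
3. Let $s_L,t_L$ be the nodes of $H_L$ above $s,t$. Compute $\min\{k,\lambda_{H_L}(s_L,t_L)\}$, and a minimum cut if this is below $k$. This takes at most $k$ augmenting paths, with unit capacities on the nets. The result is the answer.
4. Delete the $4k$ new pins.

**Rebuilding** follows the schedule of Bentley and Saxe [4]. After the $j$-th operation, whether an update or a query, do the following for $i=0,\dots,L-1$ in order: call Reset$(i)$ if $2^{L-i}$ divides $j$, and then in either case call Clean$(i)$.

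### 5.3 Correctness

When $s$ is inserted, it and all clusters above it are new singletons. The same holds for $t$. A singleton cluster is never split, and an existing cluster gains a node only when one of its nodes is split. No reset occurs during a query. So all these clusters are still singletons in step 3, and Lemma 4 applies at every level.

Step 3 therefore finds $\min\{k,\lambda(s,t)\}$ in the augmented hypergraph $H_0$, and a minimum separating set if this value is below $k$.

Every set of original nets that separates $x$ from $y$ also separates $s$ from $t$. Conversely, removing fewer than $k$ nets leaves $s$ connected to $x$ and $t$ connected to $y$. If such a set separates $s$ from $t$, its original nets therefore separate $x$ from $y$. Hence the returned value and cut are correct.

### 5.4 Sizes and running time

An *epoch* of level $i$ begins at initialization or with Reset$(i)$. It ends just before the next Reset$(j)$ with $j\le i$. If $j<i$, then Reset$(i)$ follows in the same rebuilding pass, since $2^{L-i}$ divides $2^{L-j}$. In between, $H_{i+1}$ is empty and Clean$(i)$ is not called.

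An epoch contains at most $2^{L-i}$ operations, and hence at most $8k\,2^{L-i}$ calls to Insert and Delete.

**Lemma 7.** Fix a moment in an epoch of level $i$. Let $u$ be the number of calls to Insert and Delete so far in the epoch, and let $W=|H_i|+u$. Then:

- **(i)** the sets split off by Clean$(i)$ so far in the epoch have total volume at most $\Lambda W$;
- **(ii)** Clean$(i)$ has promoted at most $W/\Delta$ heavy nets so far in the epoch;
- **(iii)** $|H_{i+1}|\le2\Gamma u+W/4$.

*Proof.* Clean$(i)$ does not change $H_i$. Apart from Clean$(i)$, only three kinds of step affect $(H_i,\mathcal P_i,T_i)$ during the epoch.

- *Insert* only adds pins. It adds at most two elements in total to the sets $T_i(X)$: one by promoting $e$, and one for the cluster of $x_i$.
- *Delete* removes at most one pin from $H_i$ and enlarges no set $T_i(X)$.
- *Promote or Split called by Clean$(i-1)$* lowers neither the volume of any cluster of $\mathcal P_i$ nor the number of pins of any net in $H_i$. **It changes no set $T_i(X)$.** It may create a cluster without terminals.

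The last item follows from Section 5.1. A promotion adds one pin on a nonterminal net. Step 3 of Split replaces each pin of the old node by one or two pins on the same net and in the same cluster.

Thus $|H_i|$ decreases only through Delete, by at most one per call. So the initial value of $|H_i|$ in the epoch, plus the sum of all its increases, is at most $W$.

(i) Let $\Psi=\sum_{X\in\mathcal P_i}\operatorname{vol}(X)\log\operatorname{vol}(X)\ge0$. All volumes are at most $N$, so one more unit of volume raises $\Psi$ by at most $\Lambda$. The initial value of $\Psi$ plus its increases is therefore at most $\Lambda W$. Splitting off a set $A$ with $\operatorname{vol}(A)\le\operatorname{vol}(X)/2$ lowers $\Psi$ by at least $\operatorname{vol}(A)$.

(ii) Consider the number of pins of $H_i$ on nonterminal nets. Its initial value plus its increases is at most $W$. Promoting a heavy net lowers it by more than $\Delta$.

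(iii) Let $\Phi=\sum_{X\in\mathcal P_i}g(|T_i(X)|)$. Then $|H_{i+1}|\le\Phi$, and $\Phi=0$ at the start of the epoch. Only the following steps raise $\Phi$:

- an Insert, by at most $2\Gamma$;
- the promotion of a heavy net by Clean$(i)$, by at most $\Gamma$;
- a split by Clean$(i)$ along a sparse set $A$, including its promotions, by at most $2\Gamma\varepsilon\operatorname{vol}(A)$, by Lemma 5.

Splits along violating sets, including their promotions, do not raise $\Phi$, again by Lemma 5. Using (i) and (ii),
$$\Phi\le2\Gamma u+\frac{\Gamma W}{\Delta}+2\Gamma\varepsilon\Lambda W=2\Gamma u+\frac W8+\frac W8 .\qquad∎$$

**Lemma 8.** Let $C=96k\Gamma$. At all times, $|H_i|\le C\,2^{L-i}$ for $0\le i\le L$.

*Proof.* We use induction on $i$. We have $|H_0|\le N\le2^L$. Between epochs of level $i$, the hypergraph $H_{i+1}$ is empty. Within an epoch, Lemma 7(iii) gives
$$|H_{i+1}|\le\frac{|H_i|}4+3\Gamma u\le\Big(\frac C4+24k\Gamma\Big)2^{L-i}=C\,2^{L-i-1}.\qquad∎$$

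In particular $|H_L|\le C$, so step 3 of a query takes $O^*(1)$ time.

Now consider any sequence of $r\ge1$ operations. The calls to Insert and Delete cost $O^*(r)$. Each call to Find that reports "linked" is charged to the tester update that made the cluster dirty.

By Lemma 7(i) and (ii), the reset that starts an epoch of level $i$ and all remaining work of Clean$(i)$ in that epoch cost $O^*(W+1)$, where $W$ is taken at the end of the epoch. This includes the tester updates that Clean$(i)$ makes at level $i+1$.

In the first epoch, $|H_i|\le|H_0|\le u$, so $W\le2u\le16kr$. There are at most $r/2^{L-i}$ later epochs, and each has $W\le(C+8k)2^{L-i}$ by Lemma 8. So each level costs $O^*(r)$. Summing over the $L$ levels proves Theorem 2. ∎

## 6. Graphs: proof of Theorem 1

### (a) Pairwise queries

For edge connectivity, apply Theorem 2 with the vertices as nodes and the edges as nets.

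For vertex connectivity, we use the reduction to element connectivity of Chuzhoy and Khanna [8], which is also used for static oracles in [21]. An $x$–$y$ *separator* is a set $Z\subseteq(V(G)\setminus\{x,y\})\cup E(G)$ whose removal disconnects $x$ from $y$. By Menger's theorem, its minimum size is $\kappa(x,y)$. If $x$ and $y$ are nonadjacent, each edge of $Z$ can be replaced by an endpoint other than $x,y$. This gives a separator consisting of vertices.

For $U\subseteq V(G)$, define a hypergraph $H_U$ whose nets are the edges of $G$ and the vertices outside $U$. For each edge $f$ and each endpoint $v$ of $f$:

- if $v\in U$, include the pin $(v,f)$;
- if $v\notin U$, include a node $z_{f,v}$ with the pins $(z_{f,v},f)$ and $(z_{f,v},v)$.

An edge update changes at most four pins, and $|H_U|=O(n^2)$. For $x,y\in U$, a set of nets separates $x$ from $y$ in $H_U$ exactly when it does so in $G$. Hence $\lambda_{H_U}(x,y)\ge\kappa(x,y)$, with equality if $U$ avoids some minimum separator.

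Maintain $H_U$ by Theorem 2 for every $U$ in the family $\mathcal F(2,k)$ on $V(G)$. There are $(k\log n)^{O(1)}$ such sets. If $\kappa(x,y)<k$, then Lemma 3 gives a member that contains $x,y$ and avoids a minimum separator. So the smallest answer over all $U\ni x,y$ is $\min\{k,\kappa(x,y)\}$. When it is below $k$, the corresponding cut is a minimum separator.

### (b) Failed vertices

Use the same construction with threshold $2k$ and the family $\mathcal F(2,2k)$. For each $U$ that contains $x,y$ and avoids $D$, temporarily add the pins $(x,v)$ and $(y,v)$ to $H_U$ for all $v\in D$.

A set of nets now separates $x$ from $y$ exactly when it consists of $D$ together with a separator of $G-D$ that avoids $U$. The minimum size is therefore at least $|D|+\kappa_{G-D}(x,y)$.

If $\kappa_{G-D}(x,y)<k$, then $D$ and a minimum separator of $G-D$ have fewer than $2k$ elements in total. By Lemma 3, equality then holds for some $U$. So we return the smallest answer minus $|D|$, capped at $k$.

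### (c) Global connectivity

We postpone deletions, in the manner of the postponed insertions of [11]. We need one observation.

*If $\kappa(G')\ge j$ and $f=xy$ is an edge of $G'$, then $\kappa(G'-f)\ge j$ if and only if $\kappa_{G'-f}(x,y)\ge j$.*

The forward direction is immediate. For the converse, suppose a set $Z$ with $|Z|<j$ separates some pair in $G'-f$. That pair is connected in $G'-Z$. So $f$ joins two components of $G'-f-Z$, and $Z$ separates $x$ from $y$ in $G'-f$.

For each $j\le k$, maintain a supergraph $G_j=G\cup P_j$ with $\kappa(G_j)\ge j$, using the structure of part (a). Here $P_j$ is a set of *pending* edges that are not in $G$. Initially $P_j$ makes $k$ fixed vertices adjacent to every other vertex. This graph is $k$-connected and has fewer than $kn$ edges.

When an edge is inserted into $G$, remove it from $P_j$ if it is pending, and otherwise insert it into $G_j$. When an edge is deleted from $G$, add it to $P_j$. After either update, repeat the following while $P_j\ne\emptyset$:

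1. Delete some pending edge $xy$ from $G_j$, and query the pair $x,y$.
2. If the answer is at least $j$, remove $xy$ from $P_j$. Otherwise reinsert $xy$ into $G_j$ and stop.

By the observation, $\kappa(G_j)\ge j$ is preserved. If $P_j$ becomes empty, then $\kappa(G)\ge j$. If the loop stops at $xy$, the query gives fewer than $j$ vertices that separate $x$ from $y$ in $G_j-xy$, and hence in its subgraph $G$. For $j=\kappa(G)+1$, this is a minimum vertex cut.

Each update causes at most one unsuccessful iteration and adds at most one pending edge. Each successful iteration removes a pending edge. So $r$ updates cause $O(kn+r)$ operations on each $G_j$.

The same argument, with edge sets as separators, maintains $\min\{k,\lambda(G)\}$. This completes the proof of Theorem 1. ∎
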